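\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bt}{\boxtimes}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}

\title{Modularity in orbifold theory for vertex operator superalgebras without rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
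\maketitle

\begin{abstract}
Let $V$ be a simple $C_2$-cofinite vertex operator superalgebra of CFT type and $G$ a finite automorphism group of $V$. We prove that the ordinary trace functions of the projective twisted modules span a representation of the full modular group, with the transformation law found by Dong and Zhao in the rational case. Neither rationality nor self-duality is assumed, and no pseudo-traces occur in the result. The statement fails if $V$ is not simple.
\end{abstract}

\section{Introduction}

Zhu \cite{Z} proved that the trace functions of a rational, $C_2$-cofinite vertex operator algebra span a module for $SL(2,\Z)$. Dong, Li and Mason \cite{DLM2} added a finite automorphism group $G$. Dong and Zhao \cite[Theorem 1]{DZ} treated a $C_2$-cofinite vertex operator superalgebra $V$, under the assumption that $V$ is $x$-rational for every $x$ in the group generated by $G$ and the parity automorphism $\sigma$. See also \cite{vE}.

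Both finiteness assumptions have been studied since. For a finitely strongly generated vertex operator algebra of CFT type, rationality implies $C_2$-cofiniteness \cite{DGRZ} (see also \cite{Liu}). Without rationality, modular invariance holds once the traces are supplemented by pseudo-traces \cite{M1}, \cite{H2}, \cite{GZ}, and Riesen \cite{R} has shown that this theory applies to finite orbifolds of simple vertex operator algebras of CFT type. Pseudo-traces bring in powers of $\log q$. They cannot be avoided if all simple modules are kept, because modular invariance of the ordinary traces then forces rationality \cite{WY}.

In this paper we remove the rationality assumption while keeping ordinary traces on both sides of the transformation law. To do so we replace the simple twisted modules by their projective covers.

We now describe the results. Let $\cT_x$ be the category of $\Z_2$-graded weak $x$-twisted $V$-modules of finite length with ordinary composition factors, with even morphisms. Let $g,h\in G$ commute. We call $M\in\cT_{\sigma g}$ \emph{$h$-stable} if it has an even linear automorphism $\phi(h)$ such that $\phi(h)Y_M(v,z)=Y_M(hv,z)\phi(h)$. Put $\phi(\sigma h)=\sigma_M\phi(h)$, where $\sigma_M$ is the parity operator of $M$, and set
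\begin{equation}\label{eq:T}
T_M(v,(g,h),\tau)=\tr_M\, o(v)\phi(\sigma h)q^{L(0)-c/24},\qquad q=e^{2\pi i\tau}.
\end{equation}
Here $o(v)=v(\wt v-1)$. This function vanishes for odd $v$. For indecomposable $M$ it depends on $\phi(h)$ only through a scalar factor. We write $\wt[v]$ for the weight of $v$ in Zhu's second grading.

\begin{thmm}\label{main}
Let $V$ be a simple $C_2$-cofinite vertex operator superalgebra of CFT type, $G$ a finite automorphism group of $V$, and $g,h\in G$ commuting elements.

(i) The category $\cT_{\sigma g}$ has finitely many simple objects, and each has a projective cover. For every $h$-stable $M\in\cT_{\sigma g}$, the series \eqref{eq:T} converges to a holomorphic function on the upper half plane $\mathfrak h$.

(ii) Let $P\in\cT_{\sigma g}$ be projective and $h$-stable, and let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL(2,\Z)$. There are constants $\gamma_{P,Q}$, independent of $v$ and $\tau$, such that for $\wt[v]=k$,
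\begin{equation}\label{eq:law}
T_P\Big(v,(g,h),\frac{a\tau+b}{c\tau+d}\Big)=(c\tau+d)^k\sum_Q\gamma_{P,Q}\,T_Q(v,(g^ah^c,g^bh^d),\tau).
\end{equation}
Here $Q$ runs over the $g^bh^d$-stable indecomposable projective objects of $\cT_{\sigma g^ah^c}$. In particular, the trace functions of the stable projective twisted modules, for all commuting pairs in $G$, span a finite-dimensional $SL(2,\Z)$-module.
\end{thmm}

The new statement is (ii). If $V$ is $x$-rational, the indecomposable projective objects of $\cT_x$ are the simple ones. A rational $V$ of CFT type is simple, so for $V$ of CFT type Theorem \ref{main} contains the transformation law of \cite{DZ}. As in \cite{vE}, we use graded modules. This is needed already for one free fermion, whose Ramond sector has no $\sigma$-stable simple ungraded module.

Theorem \ref{main} also improves the result for simple modules. Rationality is needed only in the sector one starts from.

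\begin{thmm}\label{main2}
Let $V,G,g,h$ be as in Theorem \ref{main}, and suppose that $V$ is $\sigma g$-rational for this one element $g$. Then \eqref{eq:law} holds for every simple $h$-stable $P\in\cT_{\sigma g}$, with suitable constants and with $Q$ running over the simple $g^bh^d$-stable objects of $\cT_{\sigma g^ah^c}$.
\end{thmm}

The closest precedents are algebraic. Projective characters are known to be preserved by the algebraic $S$-transformation for small quantum groups \cite{La}, factorizable ribbon Hopf algebras \cite{CW} and factorizable finite tensor categories \cite{GR}. For the triplet algebras the analytic statement can be read off from the characters \cite{FGST}. Theorem \ref{main} is the analytic statement for trace functions in general, including twisted sectors and superalgebras. Our proof does not compare the analytic and categorical modular transformations. It applies Huang's theorem \cite{H2} with an insertion from the injective hull of a fixed point subalgebra.

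Section 8 shows that neither the projectivity of $P$ nor the simplicity of $V$ can be omitted. We do not remove the assumptions of CFT type and $C_2$-cofiniteness. We also do not know whether the space in Theorem \ref{main} is the largest modular invariant space of ordinary trace functions.

The paper is arranged as follows. Section 2 collects the elliptic functions that we need. Section 3 concerns fixed points of abelian groups. In Section 4 we prove that the module category of such a fixed point algebra is rigid, and in Section 5 we compare its projective objects with the projective twisted modules. Section 6 separates the trace functions of different commuting pairs. The main theorems are proved in Section 7, and Section 8 contains two examples.

\section{$P$-functions}

Fix $\tau\in\mathfrak h$. A meromorphic function $F$ on $\C$ has \emph{multipliers} $(\alpha,\beta)$ if $F(z+2\pi i)=\alpha F(z)$ and $F(z+2\pi i\tau)=\beta F(z)$. Nonzero functions with distinct multipliers are linearly independent.

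Let $\lambda$ and $\mu=e^{2\pi im}$, $0\le m<1$, be roots of unity. With $k$ running over $m+\Z$, put
\begin{equation}\label{eq:P}
P_{\mu,\lambda}(z)=\frac{e^{mz}}{e^z-1}-\sum_{k<m}\frac{e^{kz}}{1-\lambda q^k}-\sideset{}{'}\sum_{k\ge m}\frac{\lambda q^ke^{kz}}{1-\lambda q^k}.
\end{equation}
The prime means that $k=0$ is left out when $(\mu,\lambda)=(1,1)$. Up to normalization this is the function $P_1$ of \cite{DLM2}. The sums converge for $|\operatorname{Re}z|<2\pi\operatorname{Im}\tau$.

Expand the first term as a geometric series on either side of the imaginary axis. For $(\mu,\lambda)\ne(1,1)$ this gives $P_{\mu,\lambda}(z)=\lambda P_{\mu,\lambda}(z+2\pi i\tau)$. So $P_{\mu,\lambda}$ continues to a function with multipliers $(\mu,\lambda^{-1})$ whose only poles are simple poles at $2\pi i(\Z+\Z\tau)$. In the same way $P_{1,1}(z)=P_{1,1}(z+2\pi i\tau)+1$, so the derivatives of $P_{1,1}$ are elliptic.

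\begin{lem}\label{ell}
Let $F\in\C((z))$. If $(\mu,\lambda)\neq(1,1)$, assume that $\Res_zP^{(j)}_{\mu,\lambda}F=0$ for all $j\ge0$. If $(\mu,\lambda)=(1,1)$, assume this for all $j\ge1$, and assume that $\Res_zF=0$. Then $F$ is the Laurent expansion at $0$ of a function with multipliers $(\mu^{-1},\lambda)$.
\end{lem}

\begin{proof}
In the first case, choose a linear combination $F_1$ of $P_{\mu^{-1},\lambda^{-1}}$ and its derivatives with the same polar part as $F$. Each $P^{(j)}_{\mu,\lambda}F_1$ is elliptic, so $F_1$ also satisfies the hypothesis. Since $P^{(j)}_{\mu,\lambda}$ has a pole of order $j+1$, the coefficients of the power series $F-F_1$ vanish one after another. In the second case, use $1,P_{1,1}',P_{1,1}'',\dots$ to match the polar part and the constant term, and argue in the same way.
\end{proof}

\section{Vertex operator superalgebras}

We use the conventions of \cite{DZ}. Thus $V=\bigoplus_{n\in\frac12\Z}V_n$, and $\sigma$ acts on $V_n$ as $(-1)^{2n}$. We say that $V$ is of \emph{CFT type} if $V_0=\C\one$ and $V_n=0$ for $n<0$. The space $C_2(V)$ is spanned by the vectors $u(-2)v$. Zhu's second structure on $V$ is
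\[
Y[u,z]=e^{z\wt u}Y(u,e^z-1)=\sum_nu[n]z^{-n-1}.
\]
Its grading $V=\bigoplus V_{[k]}$ is given by $L[0]=L(0)+\frac12L(1)+\cdots$, and $L[-1]=L(-1)+L(0)$.

Until Section 8, $V$ is simple, $C_2$-cofinite and of CFT type. By simplicity (cf.\ \cite{DM}),
\begin{equation}\label{eq:simple}
V=\operatorname{span}\{u(j)v\mid u\in V,\ j\in\Z\}\qquad\text{for every homogeneous }v\ne0.
\end{equation}
Let $K$ be a finite abelian automorphism group containing $\sigma$. Write $V=\bigoplus_\chi V^\chi$ for the decomposition under the characters of $K$, and put $W=V^K$. By \eqref{eq:simple}, $W$ is a simple vertex operator algebra of CFT type and each nonzero $V^\chi$ is a simple $W$-module. Moreover, if $V^\chi\neq0$, the coefficients of $Y[u,z]v$ with $u\in V^\chi$ and $v\in V^{\chi^{-1}}$ span $W$.

For purely even $V$ the next result is due to Miyamoto \cite{M2}, and Riesen \cite{R} extended it to all finite groups. We give a proof that covers superalgebras.

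\begin{prop}\label{c2}
$W$ is $C_2$-cofinite.
\end{prop}

\begin{proof}
Choose a finite set $\cX$ of homogeneous $K$-eigenvectors of positive weight that spans $V$ modulo $\C\one+C_2(V)$. Let $G_d$ be the span of the vectors $a^1(j_1)\cdots a^n(j_n)\one$ with $a^i$ homogeneous, $j_i\in\Z$ and $\sum\wt a^i\le d$. By the iterate formula and induction on weight, it suffices to use $a^i\in\cX$. By the commutator formula, modulo $G_{d-1}$ the factors of such a vector supercommute, and the vector vanishes if some $j_i\ge0$. Also $C_2(V)\cap V_m\subset G_{m-1}$.

Let $f\neq0$ be a linear function on $W_N$ that vanishes on $C_2(W)\cap W_N$. We must bound $N$. Extend $f$ by zero on the other weight spaces and $K$-eigenspaces of $V$. Then $f(u(-j)v)=0$ for $u\in W$, $v\in V$ and $j\ge2$.

For homogeneous $K$-eigenvectors $a^1,\dots,a^n$ with a common order of locality $L$, put
\[
F=f\big(Y(a^1,z_1)\cdots Y(a^n,z_n)\one\big),\qquad R=\prod_{i<j}(z_i-z_j)^L\,F.
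\]
Then $R$ is a homogeneous polynomial of degree $N-\sum\wt a^i+L\binom n2$. Call $S\subset\{1,\dots,n\}$ \emph{neutral} if the product of the characters of the $a^i$, $i\in S$, is trivial. Let $1_S\in\C^n$ be the indicator vector of $S$. We claim that
\begin{equation}\label{eq:deg}
\deg_tR(z+t1_S)\le L|S|(n-|S|)\qquad\text{for neutral }S.
\end{equation}
By locality we may take $S=\{1,\dots,s\}$. By associativity, $R(z+t1_S)$ is the product of the shifted factors $(z_i-z_j)^L$ with
\[
f\big(Y(Y(a^1,z_1)\cdots Y(a^s,z_s)\one,t)\,Y(a^{s+1},z_{s+1})\cdots Y(a^n,z_n)\one\big).
\]
This series has no positive powers of $t$, because $Y(a^1,z_1)\cdots Y(a^s,z_s)\one$ has coefficients in $W$. This proves \eqref{eq:deg}.

Put $e=|K|$. If a character occurs at $e+1$ or more positions, then every $e$-element set of these positions is neutral, and the indicator vectors of these sets span the coordinate vectors of these positions.

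We first show that $F\neq0$ for some $a^i\in\cX$ with $n$ bounded independently of $f$. Take $d$ minimal with $f(G_d)\ne0$, and choose $a^i\in\cX$ with $\sum\wt a^i=d$ and $F\ne0$. By minimality, $F$ is itself a polynomial. Hence \eqref{eq:deg} says that $F(z+t1_S)$ is independent of $t$ for neutral $S$, and so $F$ depends on at most $e^2$ variables. Reorder so that these are $z_1,\dots,z_s$, and set the others to zero. Then
\[
f\big(Y(a^1,z_1)\cdots Y(a^s,z_s)y\big)\neq0,\qquad y=a^{s+1}(-1)\cdots a^n(-1)\one.
\]
By minimality again, $y\notin C_2(V)$. So $\wt y$ is bounded, and therefore so is $n$.

For each $x\in\cX$, use \eqref{eq:simple} to fix a homogeneous $K$-eigenvector $x^*$ and an integer $j$ with $x^*(j)x=\one$. Append $e+1$ copies of every pair $x^*,x$ to the right of $a^1,\dots,a^n$. The old $F$ is a coefficient of the new one, so the new polynomial $R$ is nonzero. Its number $n'$ of variables is bounded, and the vectors involved lie in a fixed finite set. Every character that occurs now occurs at least $e+1$ times. Hence there is a basis of $\C^{n'}$ consisting of indicator vectors of neutral sets. By \eqref{eq:deg}, $R$ has degree at most $Ln'^2$ in each of the corresponding linear coordinates. This bounds $\deg R$, and hence $N$.
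\end{proof}

\section{Projective modules for a vertex operator algebra}

In this section $W$ is any simple $C_2$-cofinite vertex operator algebra of CFT type, and $\cC$ is the category of weak $W$-modules of finite length. These are the grading-restricted generalized modules \cite{ABD}, \cite{H1}. By \cite{H1} and \cite{HLZ}, $\cC$ is a finite abelian category with a braided monoidal structure. The product $\bt$ is right exact, the unit is $W$, and $\Hom(X\bt Y,Z)$ is the space of logarithmic intertwining operators of type $\binom{Z}{X\,Y}$. For contragredient modules there are natural isomorphisms $\Hom(X\bt Y,W')\cong\Hom(X,Y')$. We denote the braiding by $c_{X,Y}$ and suppress associativity and unit isomorphisms.

\begin{thm}\label{rigid}
$\cC$ is rigid. Consequently $\bt$ is exact, the projective and injective objects coincide, and $Q\bt X$ is projective whenever $Q$ is.
\end{thm}

The consequences are standard \cite[Section 2]{EO}. For self-dual $W$, rigidity is a theorem of McRae, quoted in \cite[Section 3]{U}. We prove the general case by adapting the growth argument of Etingof and Penneys \cite{EP}. The first two lemmas replace self-duality. For regular $W$ the first is due to Wang and Yang \cite{WY} (see \cite[Proposition 3.2]{SY}).

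\begin{lem}\label{shift}
There is $b\in W_1$ such that $L(1)x=2b(1)x$ for all $x\in W_1$.
\end{lem}

\begin{proof}
The form $(x,y)\mapsto x(1)y\in\C\one$ on $W_1$ is symmetric, so it suffices to show that $L(1)$ kills its radical. Suppose instead that $x(1)W_1=0$ and $L(1)x=\one$. Skew symmetry gives $x(0)x=0$, so all modes of $x$ commute.

We claim that $x(0)$ is nilpotent on each $W_n$. Otherwise let $w$ be a homogeneous eigenvector of least weight for some eigenvalue $\alpha\ne0$. Then $x(1)w=0$. Choose a homogeneous $u$ of least weight such that $u(j)w=\one$ for some $j$. Then $(x(1)u)(j-1)w\in\C\one$ vanishes by the choice of $u$. Since $u(j-1)w\in W_1$, we get
\[
0=x(1)u(j-1)w=(x(0)u)(j)w=-u(j)x(0)w=-\alpha\one,
\]
a contradiction.

Put $y=x+\frac12\one\in W_{[1]}$, $v_n=y[-1]^n\one\in W_{[n]}$ and $Z(v,\tau)=\tr_Wo(v)q^{L(0)-c/24}$. We have $y[j]v_n=0$ for $j\ge0$, and $x(0)$ commutes with $o(v_n)$. Zhu's recursion formula \cite[Proposition 4.3.5]{Z} gives
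\[
Z(v_{n+1},\tau)=\tr_W\big(x(0)+\tfrac12\big)o(v_n)q^{L(0)-c/24}=\tfrac12Z(v_n,\tau).
\]
For $v\in W_{[n]}$, the function $\tau^{-n}Z(v,-1/\tau)$ is a value of a 1-point function. It therefore has a unique expression as a polynomial in $\tau$ whose coefficients are finite sums of series in $q^\lambda\C[[q]]$, $\lambda\in\C$ (\cite{DLM2}, \cite[Section 5]{DZ}). The polynomial for $Z(\one,-1/\tau)=2^nZ(v_n,-1/\tau)$ is thus divisible by $\tau^n$ for every $n$. This is impossible, since $Z(\one,\tau)\ne0$.
\end{proof}

\begin{lem}\label{dual}
There is an anti-equivalence $Y\mapsto Y^\vee$ of $\cC$ with natural isomorphisms $\Hom(X\bt Y,W)\cong\Hom(X,Y^\vee)$.
\end{lem}

\begin{proof}
For any simple $W$ of CFT type and any $b$ as in Lemma \ref{shift}, the operator $b(0)$ is diagonalizable on $W$ with eigenvalues in $\frac12\Z$ \cite[Theorem 3.9(1)]{SY}. Put $\beta=-2b$ and consider Li's operator
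\[
\Delta(z)=z^{\beta(0)}\exp\Big(\sum_{k\ge1}\frac{\beta(k)}{-k}(-z)^{-k}\Big).
\]
On a module, $z^{\beta(0)}$ is defined by the Jordan decomposition of $\beta(0)$. By \cite{Li2}, the vertex operators $Y_X(\Delta(z)v,z)$ define a module $X^\Delta$, and $\cY\mapsto\cY(\Delta(z)\,\cdot\,,z)$ takes intertwining operators of type $\binom Z{X\,Y}$ to those of type $\binom{Z^\Delta}{X\,Y^\Delta}$. These identities rest on the commutator and iterate formulas for $\beta$ and on
\[
\Delta(z)\omega=\omega+\beta z^{-1}+\kappa\one z^{-2},\qquad\kappa\in\C.
\]
They do not require $L(1)\beta=0$, and they allow powers of $\log z$. Both constructions are inverted by using $-\beta$. In particular $X\mapsto X^\Delta$ is an autoequivalence of $\cC$.

The Virasoro operators of degrees $0$ and $1$ on $W^\Delta$ are $L(0)+\beta(0)+\kappa$ and $L(1)+\beta(1)$. So the projection of $W$ onto $W_0=\C$ is a vector of $(W^\Delta)'$, and by Lemma \ref{shift} it is killed by $L(-1)$. Such a vector gives a nonzero homomorphism $W\to(W^\Delta)'$ \cite{Li1}. Both modules are simple, so $W^\Delta\cong W'$. Hence
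\[
\Hom(X\bt Y,W)\cong\Hom(X\bt Y^\Delta,W')\cong\Hom(X,(Y^\Delta)'),
\]
and we take $Y^\vee=(Y^\Delta)'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Fix $X\in\cC$, and let $\ev:X^\vee\bt X\to W$ correspond to the identity of $X^\vee$. By Lemma \ref{dual}, for every $A\in\cC$ we have bijections
\begin{equation}\label{eq:perf}
\begin{aligned}
\Hom(A,X^\vee)&\to\Hom(A\bt X,W),& t&\mapsto\ev(t\bt1),\\
\Hom(A,X)&\to\Hom(X^\vee\bt A,W),& t&\mapsto\ev(1\bt t).
\end{aligned}
\end{equation}
Set
\[
E=X\bt X^\vee,\qquad e=\ev\circ\, c_{X^\vee,X}^{-1}:E\to W,\qquad a=1\bt\ev:E\bt X\to X.
\]
Using \eqref{eq:perf} and the naturality of the braiding we obtain natural bijections
\begin{equation}\label{eq:int}
\Hom(A\bt X,X)\cong\Hom(A\bt E,W)\cong\Hom(A,E^\vee),
\end{equation}
the first being $t\mapsto e(t\bt1)$. Let $\Phi:E\to E^\vee$ correspond to $a$, and let $\nu:N\to E$ be its kernel. A morphism $s:A\to E$ factors through $\nu$ if and only if $a(s\bt1)=0$.

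We claim that $e\nu=0$. If not, $e\nu$ is surjective, since $W$ is simple. Write $X^n$ for the $n$-th tensor power of $X$. For $1\le j\le n$ define
\begin{align*}
s_j&=(1\bt\ev\bt1)(c_{X^\vee,X^{j-1}}\bt1):\ X^\vee\bt X^n\to X^{n-1},\\
t_j&=(c_{X^\vee,X^j}^{-1}\bt1)(1\bt\nu\bt1):\ X^{j-1}\bt N\bt X^{n-j}\to X^\vee\bt X^n.
\end{align*}
By the hexagon axiom $s_jt_j=1\bt e\nu\bt1$, which is surjective. For $l>j$ put $Y=X^{l-j-1}$. Up to identity factors on both sides, $s_lt_j$ is
\[
(1_X\bt1_Y\bt\ev)(1_X\bt c_{X^\vee,Y}\bt1_X)(\nu\bt1_Y\bt1_X).
\]
Following this morphism by the isomorphism $c_{X,Y}$ gives $(1_Y\bt a(\nu\bt1_X))(c_{N,Y}\bt1_X)=0$. So $s_lt_j=0$ for $l>j$.

Let $Z_n=(X^\vee)^n\bt X^n$. Suppose that $\sum_lf_l(1\bt s_l)=0$ with $f_l\in\Hom(Z_{n-1},W)$. Composing in turn with $1\bt t_1,\dots,1\bt t_n$ shows that all $f_l$ vanish. By induction, $\dim\Hom(Z_n,W)\ge n!$. On the other hand, there are finitely many simple objects and $\bt$ is right exact. So lengths satisfy $\ell(A\bt B)\le C\ell(A)\ell(B)$ for a constant $C$, and $\dim\Hom(Z_n,W)\le\ell(Z_n)$ grows at most exponentially. This contradiction proves the claim.

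Now let $t:E^\vee\bt X\to X$ correspond to the identity of $E^\vee$ under \eqref{eq:int}. Then $e(t\bt1)$ is the evaluation morphism of $E$. Since $a(t\bt1\bt1)=t(1\bt a)$, the morphism $(t\bt1)(1\bt\nu):E^\vee\bt N\to E$ factors through $\nu$. By the claim, $e(t\bt1)(1\bt\nu)=0$. Applying \eqref{eq:perf} to $E$ gives $\nu=0$.

Thus $\Phi$ is injective, and it is an isomorphism because $\ell(E)=\ell(E^\vee)$. By \eqref{eq:int} there is $i:W\to X\bt X^\vee$ with $(1\bt\ev)(i\bt1)=1_X$. Then $r=(\ev\bt1)(1\bt i)$ satisfies $\ev(r\bt1)=\ev$, so $r=1_{X^\vee}$ by \eqref{eq:perf}. Hence $X^\vee$ is a left dual of $X$. As $\cC$ is braided, it is also a right dual.
\end{proof}

\section{Twisted modules}

We return to $V$, $K$ and $W=V^K$. Section 4 applies to $W$ by Proposition \ref{c2}. For $x\in K$, the objects of $\cT_x$ are exactly the $\Z_2$-graded weak $x$-twisted $V$-modules that belong to $\cC$ as $W$-modules. Since $V$ is simple, it acts faithfully on every nonzero twisted module. So there are no nonzero homomorphisms between modules twisted by different elements.

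We use the following result of \cite[Section 4]{Mc}, which builds on \cite{CKM}. The superalgebra $V$ is an algebra in the category of $\Z_2$-graded objects of $\cC$, and its modules in that category are precisely the finite direct sums of objects of the categories $\cT_x$, $x\in K$. Induction $Q\mapsto V\bt Q$ is left adjoint to restriction.

\begin{prop}\label{proj}
(1) If $Q\in\cC$ is projective, then $V\bt Q=\bigoplus_{x\in K}Q_x$ with $Q_x$ projective in $\cT_x$. For $k\in K$, the map $\phi(k)=k\bt1$ preserves $Q_x$ and makes it $k$-stable.

(2) Each $\cT_x$ has enough projectives and finitely many simple objects. Every projective object of $\cT_x$ is projective as a $W$-module.
\end{prop}

\begin{proof}
(1) Induction preserves projectives because restriction is exact. The map $\phi(k)$ intertwines the actions of $v$ and $kv$, so it takes the $x$-twisted summand to the $kxk^{-1}$-twisted one. As $K$ is abelian, these are the same.

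(2) Every object of $\cT_x$ is a quotient of a finite sum of modules $V\bt Q$ and their parity reversals, where $Q$ is a projective generator of $\cC$. This gives the first assertion. A projective object is a direct summand of such a sum, and $V\bt Q$ is projective over $W$ by Theorem \ref{rigid}.
\end{proof}

\section{Trace functions}

Let $g,h\in K$ and $M\in\cT_{\sigma g}$. An \emph{$h$-map} of $M$ is an even linear map $\psi:M\to M$ with $\psi Y_M(v,z)=Y_M(hv,z)\psi$. Put
\[
T_{M,\psi}(v)=\tr_Mo(v)\sigma_M\psi\, q^{L(0)-c/24}.
\]
This series is additive along $\psi$-stable filtrations by submodules.

\begin{lem}\label{split}
$T_{M,\psi}$ is a linear combination of the series $T_N(\,\cdot\,,(g,h),\tau)$, where $N$ runs over the $h$-stable indecomposable summands of $M$. It is also such a combination with $N$ running over the $h$-stable composition factors of $M$.
\end{lem}

\begin{proof}
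Suppose first that $M$ is indecomposable. If $\psi$ is not invertible, then some power of $\psi$ is a non-invertible endomorphism, so $\psi$ is nilpotent. The filtration by the submodules $\ker\psi^i$ then gives $T_{M,\psi}=0$. If $M$ is $h$-stable, choose a scalar $\alpha$ such that $\psi-\alpha\phi(h)$ is not invertible. Then $T_{M,\psi}=\alpha T_M$.

In general, decompose $M$ into indecomposables. Only the diagonal blocks of $\psi$ contribute to the trace, and they are $h$-maps. This proves the first assertion. For the second, apply the first to the layers of the socle filtration, which $\psi$ preserves.
\end{proof}

The lemma applies equally to $W$-modules and their endomorphisms. For $X\in\cC$ write
\[
Z_X(v,\tau)=\tr_Xo(v)q^{L(0)-c/24},\qquad v\in W.
\]
The map $\phi(\sigma h)$ is $W$-linear. So the restriction of $T_M(\,\cdot\,,(g,h),\tau)$ to $W$ is a linear combination of the series $Z_X$ with $X$ simple. These converge to holomorphic functions on $\mathfrak h$, because $W$ is $C_2$-cofinite \cite{Z}, \cite{DLM2}.

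\begin{lem}\label{van}
If $K=\langle g,h,\sigma\rangle$, then $T_M(v,(g,h),\tau)=0$ for $v\in V^\chi$ with $\chi\ne1$.
\end{lem}

\begin{proof}
If $\chi(\sigma)\neq1$, then $o(v)\phi(\sigma h)$ is odd and has trace zero. If $\chi(g)\ne1$, then $o(v)=0$ on a $\sigma g$-twisted module. Finally, conjugation by $\phi(h)$ multiplies the trace by $\chi(h)$.
\end{proof}

We say that a linear function $S:W\to\C$ has \emph{type $(g,h)$ at $\tau$} if, for all $\chi$ and all $u\in V^\chi$, $v\in V^{\chi^{-1}}$, the series $S(Y[u,z]v)$ is the Laurent expansion of a function with multipliers $(\chi(g),\chi(h)^{-1})$. For a function $S(v,\tau)$ on $W\times\mathfrak h$, linear in $v$, define
\[
(S|\gamma)(v,\tau)=(c\tau+d)^{-k}S(v,\gamma\tau),\qquad v\in W_{[k]},
\]
and extend linearly.

\begin{lem}\label{type}
Let $M\in\cT_{\sigma g}$ be $h$-stable, and let $T$ be the restriction of $T_M(\,\cdot\,,(g,h),\cdot\,)$ to $W$. At every $\tau$, the function $T$ has type $(g,h)$ and $T|\gamma$ has type $(g^ah^c,g^bh^d)$.
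\end{lem}

\begin{proof}
This is the recursion argument of \cite{Z}, \cite{DLM2}, \cite{DZ}, which does not need $M$ to be simple. Let $u\in V^\chi$ and $v\in V^{\chi^{-1}}$. Put $\epsilon=\chi(\sigma)$, $\lambda=\chi(h)^{-1}$ and $\mu=\chi(g)^{-1}=e^{2\pi im}$ with $0\le m<1$. For homogeneous $u$ write $u_k=u(\wt u-1+k)$, $k\in m+\Z$, and extend linearly. The twisted Jacobi identity gives
\begin{align}
o\big(\Res_ze^{kz}Y[u,z]v\big)&=u_kv_{-k}-\epsilon v_{-k}u_k,\label{eq:J1}\\
o\Big(\Res_z\frac{e^{mz}}{e^z-1}Y[u,z]v\Big)&=\sum_{k<m}u_kv_{-k}+\epsilon\sum_{k\ge m}v_{-k}u_k.\label{eq:J2}
\end{align}
Write $\langle A\rangle=\tr_MA\phi(\sigma h)q^{L(0)-c/24}$ and $F(z)=T(Y[u,z]v,\tau)$. Cyclicity of the trace gives $\langle v_{-k}u_k\rangle=\epsilon\lambda q^k\langle u_kv_{-k}\rangle$. So by \eqref{eq:J1},
\begin{equation}\label{eq:cyc}
(1-\lambda q^k)\langle u_kv_{-k}\rangle=\Res_ze^{kz}F(z).
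\end{equation}
Substitute this into \eqref{eq:J2} and compare with \eqref{eq:P}. We find that $\Res_zP_{\mu,\lambda}F$ equals $0$ if $(\mu,\lambda)\ne(1,1)$, and equals $\epsilon\langle v_0u_0\rangle$ otherwise. In the second case $\Res_zF=0$ by \eqref{eq:cyc}. Replacing $u$ by $L[-1]u$ differentiates $F$ and makes $u_0$ zero. So Lemma \ref{ell} applies, and $T$ has type $(g,h)$.

For $u\in V_{[k]}$ and $v\in V_{[l]}$ we have
\[
(T|\gamma)(Y[u,z]v,\tau)=(c\tau+d)^{-k-l}\,T\Big(Y\Big[u,\frac z{c\tau+d}\Big]v,\gamma\tau\Big).
\]
The second assertion follows from $1/(c\tau+d)=a-c\,\gamma\tau$ and $\tau/(c\tau+d)=d\,\gamma\tau-b$.
\end{proof}

\begin{lem}\label{indep}
Fix $\tau$. If $S_{x,y}$ has type $(x,y)$ for each $x,y\in K$, and $\sum_{x,y}S_{x,y}=0$, then every $S_{x,y}$ is zero.
\end{lem}

\begin{proof}
Take $\chi$ with $V^\chi\ne0$, and group the terms according to $(\chi(x),\chi(y))$. Functions with distinct multipliers are independent, so each partial sum vanishes on $Y[u,z]v$ for $u\in V^\chi$ and $v\in V^{\chi^{-1}}$. The coefficients of these series span $W$, so each partial sum is zero. Repeat this inside each group with the other characters. Since $K$ acts faithfully on $V$, the characters that occur separate its elements.
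\end{proof}

\section{The main theorems}

Let $\cP_W$ be the span of the functions $Z_Q$ on $W\times\mathfrak h$ with $Q\in\cC$ projective. We first treat the untwisted case.

\begin{thm}\label{untw}
$\cP_W$ is stable under $SL(2,\Z)$.
\end{thm}

Let $\iota:W\to I$ be an injective hull in $\cC$. Consider data consisting of
\begin{itemize}
\item a finite-dimensional algebra $B$ with a symmetric linear function $\varphi$;
\item a module $X\in\cC$ with a right action of $B$ by $W$-endomorphisms, such that $X$ is projective over $B$;
\item a $B$-linear morphism $m:I\bt X\to X$.
\end{itemize}
The pseudo-trace $\Tr^\varphi$ of an endomorphism of a finitely generated projective $B$-module is $\varphi$ applied to its Hattori--Stallings trace. It is cyclic. To each datum we attach the function
\begin{equation}\label{eq:ps}
Z(v,\tau)=\Tr^\varphi_X\,f\,o(v)\,q^{L(0)-c/24},\qquad f=m(\iota\bt1):X\to X,\quad v\in W.
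\end{equation}

We use the case of one insertion in Huang's theorem \cite[Theorem 5.5]{H2}, which holds for every $C_2$-cofinite vertex operator algebra without negative weights. It says that, for a fixed vector $w$ in a grading-restricted generalized module, the modular transform of a shifted pseudo-trace of a geometrically modified intertwining operator at $w$ is a linear combination of such pseudo-traces at $w$. The intertwining operator $\cY$ given by $m$ satisfies $\cY(\iota v,z)=fY_X(v,z)$. The geometric modification commutes with $\iota$ and carries $W_k$ onto $W_{[k]}$. Taking $w\in\iota(W)$, we obtain the following.

\begin{thm}[Huang]\label{huang}
The series \eqref{eq:ps} converge on $\mathfrak h$. For each such $Z$, each $\gamma\in SL(2,\Z)$ and each $v\in W$, the function $(Z|\gamma)(v,\cdot\,)$ is a linear combination of functions $\tilde Z(v,\cdot\,)$ with $\tilde Z$ of the form \eqref{eq:ps}.
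\end{thm}

The key point is that, because $I$ is injective, these pseudo-traces are ordinary traces.

\begin{prop}\label{key}
The functions \eqref{eq:ps} span $\cP_W$.
\end{prop}

\begin{proof}
Let $Q$ be projective. By Theorem \ref{rigid}, $\iota\bt1:Q\to I\bt Q$ is a monomorphism and $Q$ is an injective object. So $\iota\bt1$ has a left inverse $m$. With $B=\C$ this exhibits $Z_Q$ in the form \eqref{eq:ps}.

For the converse, let $F(X)$ be the sum of the generalized $L(0)$-eigenspaces of $X$ whose eigenvalues are lowest weights of simple modules. The functor $F$ is exact and faithful, so $F\cong\Hom(Q,-)$ for a projective generator $Q$. It identifies $\cC$ with the category of finite-dimensional modules over $A=\End(Q)^{\mathrm{op}}$, and it identifies the functor $I\bt-$ with $D\otimes_A-$ for an $A$-bimodule $D$.

By Theorem \ref{rigid}, the functor $I\bt-$ is exact and takes projective values. Exactness means that $D$ is projective as a right module. Hence for $A$-modules $Y_1,Y_2$,
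\[
\operatorname{Ext}^1_{A\otimes A^{\mathrm{op}}}\big(D,\Hom_\C(Y_1,Y_2)\big)\cong\operatorname{Ext}_A^1(D\otimes_AY_1,Y_2)=0.
\]
Every simple bimodule has the form $\Hom_\C(Y_1,Y_2)$. So $D$ is a projective bimodule, that is, a summand of $(A\otimes A)^{\oplus r}$ for some $r$. Thus $I\bt-$ is a direct summand of the functor $X\mapsto Q^{\oplus r}\otimes_\C F(X)$.

Now take a datum as above and put $R=Q^{\oplus r}$. Since $f$ factors through $I\bt X$, we can write $f=\beta\alpha$ with
\[
X\xrightarrow{\ \alpha\ }R\otimes F(X)\xrightarrow{\ \beta\ }X.
\]
Both maps are $W$-linear, and by naturality they are $B$-linear. The $B$-module $F(X)$ is a summand of $X$, so it is projective. Write $\alpha\beta=\sum_ia_i\otimes b_i$ with $a_i\in\End_W(R)$ and $b_i\in\End_B(F(X))$. Cyclicity on each generalized weight space gives
\[
Z(v,\tau)=\Tr^\varphi_{R\otimes F(X)}\,\alpha\beta\,o(v)q^{L(0)-c/24}
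=\sum_i\Tr^\varphi_{F(X)}(b_i)\,\tr_R\,a_i\,o(v)q^{L(0)-c/24}.
\]
By Lemma \ref{split}, the last expression lies in $\cP_W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{untw}]
We may assume that $W\neq\C\one$. Then every simple $W$-module is infinite-dimensional. Let $Z_1,\dots,Z_r$ be a basis of $\cP_W$, and let $S=Z|\gamma$ with $Z\in\cP_W$. Regard these as linear maps from $W$ to functions on $\mathfrak h$. By Theorem \ref{huang} and Proposition \ref{key},
\begin{equation}\label{eq:loc}
S(v)\in\operatorname{span}\{Z_1(v),\dots,Z_r(v)\}\qquad\text{for every }v\in W.
\end{equation}
It remains to choose the coefficients independently of $v$. We use a reflexivity argument as in \cite{Lar}.

Let $M^1,\dots,M^s$ be the simple $W$-modules. For any $N$, the nonzero homogeneous subspaces $M^j(n)$ with $n\le N$ are inequivalent simple modules for the algebra $A_N(W)$ \cite{DLM1}. So $o(v)$ can be prescribed arbitrarily on them. We can therefore choose $v_0,v_1\in W$ such that the $2s$ series $Z_{M^j}(v_0)$, $Z_{M^j}(v_1)$ are nonzero and have distinct leading exponents. The $Z_i$ are independent linear combinations of the $Z_{M^j}$. Hence the $2r$ functions $Z_i(v_0)$, $Z_i(v_1)$ are linearly independent.

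Subtracting an element of $\cP_W$ from $S$, we may assume that $S(v_0)=0$. For $v\in W$ and $t\ne0$, condition \eqref{eq:loc} at $v_0+tv$ gives
\[
S(v)\wedge Z_1(v_0+tv)\wedge\dots\wedge Z_r(v_0+tv)=0.
\]
The left side is a polynomial in $t$, so it also vanishes at $t=0$. Thus all values of $S$ lie in the span of the $Z_i(v_0)$. For all but finitely many $t$, this span meets the span of the $Z_i(v_1+tv)$ only in $0$, and then $S(v_1+tv)=0$ by \eqref{eq:loc}. Hence $S(v)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $K=\langle g,h,\sigma\rangle$ and $W=V^K$. Part (i) follows from Proposition \ref{proj}, Lemma \ref{van} and the convergence on $W$ noted in Section 6.

For (ii), put $(g',h')=(g^ah^c,g^bh^d)$. Then $K=\langle g',h',\sigma\rangle$ as well, so by Lemma \ref{van} it suffices to prove \eqref{eq:law} for $v\in W$. Let $T$ be the restriction of $T_P(\,\cdot\,,(g,h),\cdot\,)$ to $W$. The module $P$ is projective over $W$ by Proposition \ref{proj}, and $\phi(\sigma h)$ is $W$-linear. So $T\in\cP_W$ by Lemma \ref{split}, and $T|\gamma\in\cP_W$ by Theorem \ref{untw}.

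Let $Q\in\cC$ be projective. The operator $|K|^{-1}\sum_k\phi(k)$ projects $V\bt Q$ onto $W\bt Q\cong Q$. In the notation of Proposition \ref{proj},
\[
Z_Q(v,\tau)=\frac1{|K|}\sum_{x,k\in K}T_{Q_x}(v,(\sigma x,\sigma k),\tau),\qquad v\in W.
\]
Hence $T|\gamma=\sum_{x,y\in K}S_{x,y}$, where $S_{x,y}$ is a linear combination, with constant coefficients, of trace functions of $y$-stable projective objects of $\cT_{\sigma x}$. By Lemma \ref{type}, $S_{x,y}$ has type $(x,y)$ and $T|\gamma$ has type $(g',h')$. Lemma \ref{indep} gives $T|\gamma=S_{g',h'}$. Decomposing the projective modules by Lemma \ref{split} yields \eqref{eq:law}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The objects of $\cT_{\sigma g}$ are admissible, so by hypothesis every submodule is the image of a module projection. For a graded submodule, the even part of such a projection is again a projection onto it. Hence $\cT_{\sigma g}$ is semisimple, and its simple objects are projective. Apply Theorem \ref{main}, and expand each $T_Q$ by the second assertion of Lemma \ref{split}.
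\end{proof}

\section{Examples}

We first take the triplet algebra $V$ of central charge $-2$, with $G=1$. It is simple, $C_2$-cofinite and of CFT type, and it is not rational. Put
\[
f_0=\frac{\eta(\tau)^4}{\eta(\tau/2)^2\eta(2\tau)^2},\qquad
f_1=\frac{\eta(\tau/2)^2}{\eta(\tau)^2},\qquad
f_2=\frac{\eta(2\tau)^2}{\eta(\tau)^2}.
\]
The simple modules of lowest weights $-\frac18$ and $\frac38$ are projective and have characters $\frac12(f_0\pm f_1)$. Those of lowest weights $0$ and $1$ have characters $\frac12(f_2\pm\eta^2)$, and both of their projective covers have character $2f_2$ (see \cite{FGST}, \cite{NT}). The span of $f_0,f_1,f_2$ is invariant under $SL(2,\Z)$, as Theorem \ref{main} requires. On the other hand $\eta(-1/\tau)^2=-i\tau\,\eta(\tau)^2$, so the transform of the vacuum character is not a linear combination of ordinary traces. Thus the projectivity of $P$ cannot be omitted.

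The second example shows that $V$ must be simple. Let $L_r$, $r=0,\frac12,\frac1{16}$, be the simple modules of the Virasoro vertex operator algebra $L_0=L(\frac12,0)$, with characters $\chi_r$. Let $V=L_0\oplus L_{1/2}$, where $L_{1/2}$ is odd and all products of two odd vectors are zero. This is a $C_2$-cofinite vertex operator superalgebra of CFT type.

On a $\sigma$-twisted module, the odd part of $V$ acts by an odd intertwining operator of $L_0$-modules whose powers of $z$ lie in $\frac12+\Z$, and any product of two of its operators is zero. By the Ising fusion rules, such an intertwining operator can only map $L_{1/16}$ to $L_{1/16}$. So an object of $\cT_\sigma$ is a sum $\bigoplus_rU_r\otimes L_r$, where the $U_r$ are finite-dimensional superspaces, together with an odd operator $d$ on $U_{1/16}$ such that $d^2=0$.

Such an object is projective exactly when $\ker d=\operatorname{im}d$. In that case every even map of $U_{1/16}$ commuting with $d$ has supertrace zero. Hence the functions $T_P(\one,(1,1),\tau)$ with $P$ projective span $\C\chi_0+\C\chi_{1/2}$. But
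\[
\chi_0(-1/\tau)=\tfrac12\chi_0(\tau)+\tfrac12\chi_{1/2}(\tau)+\tfrac1{\sqrt2}\chi_{1/16}(\tau),
\]
so \eqref{eq:law} fails for this $V$.

\end{document}
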